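# Spectra of Diophantine Exponents Are Not Semi-Algebraic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every non-scalar diagonal flow on lattices of rank $n\ge4$, the joint spectrum of the ordinary and uniform exponents is not semi-algebraic. For the standard flow this settles a question left open by Roy. For that flow we also show that the spectra of Laurent and of Schmidt and Summerer define the integers, and that every effectively closed subset of $[0,1]$ is a line section of some spectrum.

## 1. Introduction

Let $\theta\in\mathbb R^{n-1}$ be such that $1,\theta_1,\dots,\theta_{n-1}$ are linearly independent over $\mathbb Q$. Diophantine exponents measure how well $\theta$ is approximated by rational points, lines, planes, and so on. The *spectrum* of a family of exponents is the set of their joint values. Describing spectra is a problem that goes back to Khintchine and Jarník; see the survey [Bu]. Here are some of the solved cases.

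| Paper | $n$ | exponents | description of the spectrum |
|---|---|---|---|
| [L1] | $3$ | the four classical exponents | Jarník's identity and explicit inequalities |
| [R2] | any | the $n-1$ ordinary exponents of [L2] | going-up and going-down inequalities |
| [Ma] | $\ge4$ | the two classical uniform exponents | German's inequalities |
| [MM] | any | a classical exponent and its uniform version | an algebraic bound on their ratio |
| [R3] | $3$ | the six exponents of [SS] | explicit inequalities |

In each row the spectrum is semi-algebraic, that is, described by finitely many polynomial equations and inequalities. Roy [R3] introduced a general notion of spectrum. He proved that every spectrum is compact and connected, and that it is semi-algebraic when $n=3$. Rivard-Cooke and Roy [RR] showed that another feature of the case $n=3$, stability under coordinatewise minimum, fails for $n\ge4$. Whether spectra remain semi-algebraic for $n\ge 4$ was left open.

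In a separate development, Solan [So] classified the trajectories of an arbitrary diagonal flow on the space of lattices, extending [SS], [R1] and [DFSU]. He follows the Harder–Narasimhan polygon along a trajectory and labels each vertex by a multiset of weights. A label can only increase while its vertex persists. He proves that every labelled path obeying this rule comes from a lattice.

In this paper we use that rule to answer the question in the negative, for every flow and every $n\ge4$. No special exponents are needed, since the answer is already negative for the exponents of Laurent [L2] and for those of Schmidt and Summerer [SS]. For these two families we prove that no algorithm decides the first-order statements about the spectrum. For Roy's general spectra, even membership of a rational point can be undecidable.

### 1.1. Structure of the Paper

Section 2 sets up the notation and states the results, and Section 3 lists some questions. Section 4 treats general flows. Section 5 sharpens the argument for the standard flow and defines the integers. Section 6 builds templates that carry out computations.

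#### 1.1.1. Ideas and their sources

(a) **Dynamics.** Bounds on two neighboring heights of the polygon force the trajectory to be almost periodic in $\log t$. A third height can move only at one phase of the period. Its lower exponent therefore records a whole number of periods. The examples are modelled on the regular graph of Schmidt and Summerer.

(b) **Definability.** We recover that whole number by taking limits of quotients, in the spirit of [H].

(c) **Computation.** Simulating machines by piecewise affine maps is a standard technique [KCG], [AMP], and the encoding of a choice by convex combinations follows Balas [Ba]. What we add is a way to force such a simulation by prescribing exponents.

#### 1.1.2. Dependencies

Sections 4, 5 and 6 are independent of each other. Section 4 uses Solan's classification. Sections 5 and 6 need only its standard case, which is Roy's theorem [R1].

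## 2. Preliminaries

### 2.1. Trajectories and Heights

Fix real weights $\eta_1\le\dots\le\eta_n$, not all equal, and put $g_t=\operatorname{diag}(e^{\eta_1t},\dots,e^{\eta_nt})$. We do not normalize the sum of the weights, since adding a constant to all of them only rescales the lattices. Let
$$U=\{u\in \mathrm{SL}_n(\mathbb R): g_{-t}ug_t\to \mathrm{Id}\text{ as }t\to\infty\}.$$

For a unimodular lattice $\Lambda$, let $L(t)=(L_1(t),\dots,L_n(t))$ be the logarithms of the successive minima of $g_t\Lambda$. The Harder–Narasimhan polygon of $g_t\Lambda$ is the lower convex hull of the points $(\operatorname{rank}\Gamma,\log\operatorname{covol}\Gamma)$, for $\Gamma\subseteq g_t\Lambda$. By Minkowski's second theorem, its height at $l$ is $L_1+\dots+L_l+O(1)$. We call $\Lambda$ *proper* if $\liminf_{t\to\infty}(L_{l+1}-L_l)<\infty$ for every $1\le l<n$.

The *standard weights* are $(0,\dots,0,1)$. For them, $U\mathbb Z^n$ consists of the lattices
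$$\Lambda_\theta=\{(x_1,\dots,x_{n-1},\,x_0+x_1\theta_1+\dots+x_{n-1}\theta_{n-1}):x\in\mathbb Z^n\}.$$
If $\Lambda_\theta$ is proper, then $1,\theta_1,\dots,\theta_{n-1}$ are linearly independent over $\mathbb Q$. Otherwise $L_1$ would be bounded. Since the $L_l$ are nondecreasing, properness would then bound all of them, whereas their sum is $t+O(1)$.

### 2.2. Templates

**Definition 2.1.** Let $P=(P_1\le\dots\le P_n)$ be a continuous piecewise linear map on a half-line $[t_0,\infty)$. Its *heights* are $M_l=P_1+\dots+P_l$. A time at which $P_l=P_{l+1}$ is a *contact of rank $l$*.

We call $P$ a *template* if $M_n(t)=(\eta_1+\dots+\eta_n)t$ and the following holds. Outside a discrete set of times, each rank $l$ that is not in contact carries a locally constant *label* $E_l$. This is a submultiset of the weights of size $l$, and:

1. the labels at a given time are nested;
2. the slope of $M_l$ is the sum of the elements of $E_l$;
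3. on an interval without contacts of rank $l$, the label $E_l$ changes only by increasing some of its elements.

A template is *proper* if it has arbitrarily late contacts of every rank. ♡

**Theorem 2.2** (Solan [So, §2.7]). *For every unimodular lattice there is a template $P$ such that $L-P$ is bounded as $t\to\infty$. Conversely, for every template there is such a lattice in $U\mathbb Z^n$.*

A proper template gives a proper lattice. For the standard weights and the lattices $\Lambda_\theta$, the theorem is due to Roy [R1] (see also [R2]). In that case we may and do take $P_1\ge0$.

**Observation 2.3.** For the standard weights, the $P_l$ are nondecreasing with sum $t$, and each rank has only two possible labels. Hence if $(s,s')$ contains no contact of rank $l$, there is a *turning time* $\tau\in[s,s']$ such that
$$P_1,\dots,P_l\text{ are constant on }[s,\tau],\qquad P_{l+1},\dots,P_n\text{ are constant on }[\tau,s'].$$
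Conversely, consider an ordered path with sum $t$ in which one coordinate at a time rises with slope $1$. It is a template provided that the rising index increases only across contacts. ♣

### 2.3. Spectra

For a function $F$ put $\underline F=\liminf_{t\to\infty}F(t)/t$ and $\overline F=\limsup_{t\to\infty}F(t)/t$.

**Definition 2.4** (following [R3]). Fix a class $\mathcal C$ of lattices that contains the proper lattices in $U\mathbb Z^n$. For the standard weights, take the $\Lambda_\theta$ with $1,\theta_1,\dots,\theta_{n-1}$ linearly independent over $\mathbb Q$. The *spectrum* of linear forms $T_1,\dots,T_m$ on $\mathbb R^n$ is
$$\operatorname{Spec}(T)=\big\{(\underline{T_1(L)},\dots,\underline{T_m(L)}):\Lambda\in\mathcal C\big\}.$$
The *height spectrum* is that of the forms $\pm(x_1+\dots+x_l)$, $1\le l<n$. The *minima spectrum* is that of the forms $\pm x_l$, $1\le l\le n$. ♡

For the standard weights, the minima spectrum is the spectrum of Schmidt and Summerer, up to an affine change of variables. The height spectrum is that of Laurent's exponents $\omega_d$ and $\hat\omega_d$, which measure ordinary and uniform approximation by rational affine subspaces of dimension $d$. Indeed, by [R2],
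$$\underline{M}_{\,n-1-d}=\frac1{1+\omega_d},\qquad \overline{M}_{n-1-d}=\frac1{1+\hat\omega_d}.$$

### 2.4. Results

**Theorem 2.5.** *Let $n\ge4$, and let the weights be arbitrary but not all equal. Then the height spectrum is not semi-algebraic. More generally, it is not definable in any o-minimal expansion of the real field.*

In particular, no finite description exists even if exponentials and logarithms are allowed.

**Theorem 2.6.** *Let $n\ge4$, let the weights be standard, and let $\Sigma$ be the height spectrum or the minima spectrum. Then $\mathbb Z$ is first-order definable, without parameters, in $(\mathbb R,+,\cdot,\Sigma)$. Consequently $\Sigma$ is not semi-algebraic, and the theory of this structure is undecidable.*

By [R3], the condition $n\ge4$ in Theorem 2.6 cannot be weakened. For the height spectrum the proof uses only $\omega_1,\hat\omega_1,\omega_2,\hat\omega_2$.

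A subset of $\mathbb R$ is *effectively closed* if its complement is the union of a computable sequence of open intervals with rational endpoints. The middle-third Cantor set is an example.

**Theorem 2.7.** *For every effectively closed $W\subseteq[0,1]$ there are an integer $n$ and linear forms $T_1,\dots,T_m$ on $\mathbb R^n$ with rational coefficients such that, for the standard weights,*
$$\{a\in\mathbb R:(a,-a,0,\dots,0)\in\operatorname{Spec}(T)\}=W.$$

Taking $W=\{0\}\cup\{1/k:\text{the $k$-th Turing machine does not halt}\}$ gives the following.

**Corollary 2.8.** *There is a single spectrum, defined by rational forms, for which no algorithm decides whether a given rational point belongs to it.*

### 2.5. Notation

The constants in $O(\cdot)$, $\ll$ and $\asymp$ depend only on the weights unless we say otherwise. Inequalities involving a time $t$ are asserted for large $t$. The threshold may depend on the template and on all parameters.

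## 3. Further Research

### 3.1. Rank three

Roy's theorem for $n=3$ concerns the standard flow, and our proof of Theorem 2.5 needs three consecutive ranks.

**Question 3.1.** Are all spectra semi-algebraic when $n=3$ and the weights are distinct?

### 3.2. Membership

In Theorem 2.7 both $n$ and the forms depend on $W$. Theorem 2.6 concerns the classical exponents, but its undecidable statements contain quantifiers.

**Question 3.2.** Is there an $n$ for which the set of rational points of the height spectrum, or of the minima spectrum, is undecidable?

## 4. General Flows — Proof of Theorem 2.5

### 4.1. Excess Heights

Put $d_l=\eta_{l+1}-\eta_l$, and let $\kappa$ be the smallest positive $d_l$. For a template define
$$m_l(t)=M_l(t)-(\eta_1+\dots+\eta_l)t,\qquad m_0=m_n=0 .$$
Then
$$0\le P_{l+1}-P_l=d_lt+m_{l-1}+m_{l+1}-2m_l. \tag{4.1}$$
A *growth point* of $m_l$ is a time at which $m_l$ is not locally constant.

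**Lemma 4.1.** *Let $1\le l<n$.*

1. *The function $m_l$ is nondecreasing, and $m_l(t)\ll t$.*
2. *Let $0\le\gamma\le1$ with $d_l+\gamma>0$. If $\gamma>0$, assume that one of $m_{l\pm1}$ is at least $\gamma t$ for large $t$. Then $m_l(2s)\gg(d_l+\gamma)s$ for every large growth point $s$ of $m_l$.*
3. *If $\overline m_l\le d_l/2+\kappa/8$, then for every large growth point $s$ of $m_l$ there is a contact of rank $l$ in $[s,4s]$.*

*Proof.* A label of size $l$ has sum at least $\eta_1+\dots+\eta_l$. These minimal sums are convex in $l$, and the heights at ranks in contact are obtained by linear interpolation. So $m_l$ is nondecreasing with bounded slope, which gives (1). In particular every $m_l$ is bounded below.

The sum of a non-minimal label exceeds the minimum by at least $\max(\kappa,d_l)$. If $s$ is a growth point and $[s,s']$ contains no contact of rank $l$, the label is non-minimal throughout $(s,s')$. Hence
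$$m_l(s')-m_l(s)\ge\max(\kappa,d_l)(s'-s).$$
For $s'=4s$ this contradicts the hypothesis of (3). For $s'=2s$ it proves (2), unless $[s,2s]$ contains a contact. In that case (2) follows from equality in (4.1). □

### 4.2. Three Ranks

We choose ranks $i,j,k$ such that $d_k>0$, the rank $j$ is adjacent to $k$, and $i$ is adjacent to a rank $p\in\{j,k\}$.

* **Case I:** $d_k>0$ for some $2\le k\le n-2$. Put $j=k+1$, $i=k-1$, $p=k$.
* **Case II:** $\eta_2=\dots=\eta_{n-1}<\eta_n$. Put $k=n-1$, $j=n-2$, $i=n-3$, $p=j$. We call this case *exceptional* if $d_i>0$, which forces $n=4$.

The remaining possibility is $\eta_1<\eta_2=\dots=\eta_n$. It reduces to Case II by the symmetry $P_l\mapsto-P_{n+1-l}$, $\eta_l\mapsto-\eta_{n+1-l}$. This symmetry replaces labels by the negatives of their complements, preserves templates, and interchanges $m_l$ and $m_{n-l}$.

For small $\varepsilon>0$ put
$$u_k=1,\qquad u_j=d_j+\varepsilon,\qquad u_i=d_i+\varepsilon u_p .$$
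Given $K\ge1$, consider the conditions
$$\underline m_k\ge\varepsilon/K,\qquad \underline m_j\ge\varepsilon u_j/K, \tag{4.2}$$
$$\overline m_j\le d_j/2+K\varepsilon, \tag{4.3}$$
$$\overline m_i\le d_i/2+K\varepsilon u_p . \tag{4.4}$$
Condition (4.4) is always omitted in the exceptional case.

**Proposition 4.2.** *For every $K$ there is $C>1$ such that the following holds for all small $\varepsilon$. If a template satisfies (4.2)–(4.4), then either $\underline m_i=0$ or*
$$C^{-N-1}\varepsilon^N\le \underline m_i/u_i\le C^{N+1}\varepsilon^N \tag{4.5}$$
*for some integer $N\ge0$.*

*Proof.* Constants here may depend on $K$, but not on $\varepsilon$. Let $l\in\{i,j,k\}$. The hypotheses and Lemma 4.1 give
$$m_l(t)\ll u_lt,\qquad m_l(2s)\gg u_ls\ \text{ at growth points $s$ of $m_l$.} \tag{4.6}$$

*Step 1: the contacts of rank $j$ are almost periodic.* If $m_j$ is constant on $[s,s']$, then $\varepsilon u_js'\ll m_j(s)\ll u_js$. Together with Lemma 4.1(3), this shows that every large $s$ is followed by a contact of rank $j$ before time $O(s/\varepsilon)$.

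Let $t$ be such a contact. By (4.1), (4.2) and (4.3),
$$m_{j-1}(t)\ll\varepsilon t,\qquad m_{j+1}(t)\ll\varepsilon t,\qquad m_j(t)\gg u_jt . \tag{4.7}$$
In particular $m_k(t)\ll\varepsilon t$. So (4.2) forces a growth point of $m_k$ between $t$ and $O(t)$. By (4.6) there is a constant $C_0>1$ with $m_k(C_0t)\gg t$. Consequently, every contact $t'\ge C_0t$ of rank $j$ satisfies $t\ll m_k(t')\ll\varepsilon t'$.

Choose a late contact $t_1$ of rank $j$, and let $t_{\nu+1}$ be the first one in $[C_0t_\nu,\infty)$. We have shown that
$$t_{\nu+1}\asymp t_\nu/\varepsilon,\qquad m_p(C_0t_\nu)\gg u_pt_\nu . \tag{4.8}$$

*Step 2: every large growth point $s$ of $m_i$ satisfies $s\asymp t_\nu$ for some $\nu$.* Suppose first that the case is not exceptional. There is a contact $s'\in[s,4s]$ of rank $i$, and (4.1) and (4.4) give $m_p(s')\ll\varepsilon u_ps'$. Choose $\nu$ with $C_0t_\nu\le s'<C_0t_{\nu+1}$. Then (4.8) gives $t_\nu\ll\varepsilon s'$, so $s\asymp t_{\nu+1}$.

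In the exceptional case, $u_i\asymp1$ and $i=j-1$. Choose $\nu$ with $t_\nu\le2s<t_{\nu+1}$. By (4.6)–(4.8),
$$s\ll m_i(t_{\nu+1})\ll\varepsilon t_{\nu+1}\ll t_\nu,$$
so $s\asymp t_\nu$.

*Step 3: the value of $\underline m_i$.* If the growth points of $m_i$ are bounded, then $\underline m_i=0$. Otherwise let $R$ be the limsup of $s'/s$ over the gaps $(s,s')$ of the set of growth points, with $R=1$ if there are no late gaps. We claim that
$$\underline m_i\asymp u_i/R. \tag{4.9}$$
The upper bound follows from $m_i(s')=m_i(s)\ll u_is$. For the lower bound at a time $t$, apply (4.6) to the last growth point $s\le t/2$, which satisfies $s\ge t/(4R)$.

By Step 2 and (4.8), each ratio $s'/s$ equals $\varepsilon^{-N}e^{O(N+1)}$ for an integer $N\ge0$. If these integers are unbounded, then $R=\infty$. Otherwise $R$ has the same form, and (4.5) follows. □

### 4.3. Exchanges

Consider $n$ points moving on a line, whose speeds are the weights in some order. Let $P(t)$ list their positions increasingly. Call the configuration *sorted* if the positions are distinct and the $l$-th point has speed $\eta_l$ for every $l$. While it is sorted, all the $m_l$ are constant.

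Let $a<b$ with $\eta_a<\eta_b$. The *exchange* $(a,b)$ starts from a sorted configuration, swaps the speeds of the $a$-th and $b$-th points, and waits until the configuration is sorted again.

**Lemma 4.3.** *Start at time $0$ from a sorted configuration with sum zero. Any locally finite sequence of exchanges produces a template. An exchange $(a,b)$ that begins at a large time $t$ ends by time $O(t)$, and it has the following effects.*

1. *If $a\le l<b$, then $m_l$ grows and there is a contact of rank $l$. The other $m_l$ do not change.*
2. *If $l\ge a$ and $\eta_{l+1}=\eta_a$, then $m_l$ increases by $P_{l+1}(t)-P_a(t)$. If $l<b$ and $\eta_l=\eta_b$, then $m_l$ increases by $P_b(t)-P_l(t)$.*

*Proof.* Label rank $l$ by the speeds of the lowest $l$ points. The swap replaces $\eta_a$ by $\eta_b$ in the labels with $a\le l<b$. After that, a label changes only at a contact of its rank. So we obtain a template.

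The positions are $O(t)$ and distinct speeds differ by at least $\kappa$, which bounds the duration. The points in places $a,\dots,b$ have speeds in $[\eta_a,\eta_b]$, so they never meet the other points. Each altered label must return to the minimal one, and this requires a contact. This proves (1).

In the first case of (2), the lowest $l$ points at the end are those that began in places $\{1,\dots,l+1\}\setminus\{a\}$. None of them has changed speed, which gives the formula. The second case is symmetric. □

**Proposition 4.4.** *There is $K$ such that, for all small $\varepsilon$ and every integer $N\ge2$, some proper template satisfies (4.2)–(4.4) and has $\underline m_i\asymp u_i\varepsilon^N$.*

*Proof.* At each large time $t_\nu=\varepsilon^{-\nu}$ we begin a *round* of at most five consecutive exchanges. The round ends by time $O(t_\nu)$. Call it *active* if $N$ divides $\nu$.

When a round begins, every $m_l$ is $O(t_{\nu-1})=O(\varepsilon t_\nu)$. By (4.1), points of equal speed are then $O(\varepsilon t_\nu)$ apart.

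**Case I.** Let $a$ be minimal with $\eta_a=\eta_{k-1}$, and let $b$ be maximal with $\eta_b=\eta_{k+2}$. A round has four steps.

1. If the round is active and $d_i>0$, exchange $(a,k)$.
2. If $d_j>0$, exchange $(k+1,b)$.
3. Exchange $(a',b')$. Here $a'=a$ if the round is active and $d_i=0$, and otherwise $a'=k$. Likewise $b'=b$ if $d_j=0$, and otherwise $b'=k+1$.
4. Exchange $(1,k-1)$ if $\eta_1<\eta_{k-1}$. Then exchange $(k+2,n)$ if $\eta_{k+2}<\eta_n$.

Step 1 changes only ranks below $k$, and step 2 only ranks above $k$.

Suppose $d_j>0$. Then $m_j$ changes only in step 2. During that step both $m_k$ and $m_{k+2}$ are $O(\varepsilon t_\nu)$, by Lemma 4.3(2). So (4.1) gives (4.3).

Suppose $d_j=0$. Then $m_j$ changes only in step 3, and it increases by $P_b-P_{k+1}=O(\varepsilon t_\nu)$. Again (4.3) holds. The same argument below $k$ gives (4.4).

**Case II.** Let $a\in\{1,2\}$ be minimal with $\eta_a=\eta_{n-1}$. An inactive round consists of the exchange $(n-2,n)$. An active round consists of $(a,n)$, followed by $(1,2)$ if $a=2$.

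By Lemma 4.3(2), $m_j$ increases by $O(\varepsilon t_\nu)$ in each round, which gives (4.3). Outside the exceptional case, $m_i$ changes only during the exchanges $(a,n)$ of active rounds. It increases by
$$P_{n-2}-P_a=(m_j-m_i)-(m_a-m_{a-1}).$$
So its new value is at most $m_j(t_\nu)+m_{a-1}(t_\nu)$ plus a constant. Here $m_j(t_\nu)\ll\varepsilon t_{\nu-1}$ and $m_{a-1}(t_\nu)\ll t_{\nu-N}$. Both are $O(\varepsilon^2t_\nu)$, and $u_p=\varepsilon$. This gives (4.4).

In both cases $m_k$ and $m_j$ grow in every round. Applying Lemma 4.1(2) first to $k$ and then to $j$ gives (4.2). Every rank has a contact in every active round, so the template is proper. Finally, $m_i$ grows exactly in the active rounds, so (4.9) gives $\underline m_i\asymp u_i\varepsilon^N$. □

*Proof of Theorem 2.5.* Fix $K$ as in Proposition 4.4. Let $S_\varepsilon$ be the set of values of $\underline m_i/u_i$ at those points of the height spectrum that satisfy (4.2)–(4.4).

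By Theorem 2.2 and the two propositions, after enlarging $C$, the set $S_\varepsilon\setminus\{0\}$ is covered by the intervals (4.5) and meets each interval with $N\ge2$. For fixed $N$ and small $\varepsilon$, the number $\varepsilon^{N+1/2}$ lies in none of these intervals. Hence the number of connected components of $S_\varepsilon$ is unbounded as $\varepsilon\to0$.

If the spectrum were definable in an o-minimal structure, the family $(S_\varepsilon)$ would be definable too. The number of components would then be bounded [vdD, Chapter 3], a contradiction. □

## 5. Defining the Integers — Proof of Theorem 2.6

From now on the weights are standard. Put $r=n-3$. Let $(F,G)=(M_r,M_{r+1})$ for the height spectrum, and $(F,G)=(P_r,P_{r+1})$ for the minima spectrum. For $\beta>0$, let $S(\beta)$ be the set of positive values of $\underline F$ at those points of the spectrum where
$$\overline G\le(1+\sqrt\beta)\beta,\qquad \underline G\ge(1-\sqrt\beta)\beta^2,\qquad \overline F\le(1+\sqrt\beta)\beta^2. \tag{5.1}$$
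This family is definable from $\Sigma$ without parameters.

### 5.1. Sharp Quantization

**Proposition 5.1.** *There is $C>0$ such that the following holds for small $\beta$. Each $x\in S(\beta)$ satisfies*
$$|\log x-N\log\beta|\le CN\sqrt\beta \tag{5.2}$$
*for some integer $N\ge3$. Conversely, for each $N\ge3$ some $x\in S(\beta)$ satisfies (5.2).*

*Proof.* Write $x\lesssim y$ for $x\le(1+O(\sqrt\beta))y$, and write $x\approx y$ if also $y\lesssim x$.

Let $P$ satisfy (5.1), with $\underline F>0$. Denote its three top coordinates by $X\le Y\le Z$, so that $X\le G$. Let $A$ be the set of large times with $X=Y$, and $B$ the set of large times with $Y=Z$.

On $A$ we have $Y\lesssim\beta t$, and so $Z\approx t$. On $B$ we have $Y\ge t/n>X$. Thus $A$ and $B$ are disjoint closed sets. Both are unbounded. Otherwise, for some $l\in\{n-2,n-1\}$, either $M_l$ or $t-M_l$ would eventually be constant. This contradicts $\underline G>0$ or $Z\ge t/n$.

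List in increasing order the bounded gaps $I_\nu$ of $B$ that meet $A$. Let $s_\nu^-$ and $s_\nu^+$ be the first and last points of $A\cap I_\nu$. Since $X<Y$ at the left end of $I_\nu$, the function $X$ grows between that end and $s_\nu^-$. By Observation 2.3, $Z$ has a constant value $h_\nu$ from $s^-_\nu$ to the right end of $I_\nu$. At that end $Y=h_\nu$. Therefore
$$s_\nu^\pm\approx h_\nu,\qquad h_\nu\le X(s_{\nu+1}^-)\lesssim\beta h_{\nu+1}. \tag{5.3}$$

Let $\tau_{\nu+1}$ be the turning time of rank $n-2$ in $[s_\nu^+,s_{\nu+1}^-]$. Then $Z(\tau_{\nu+1})=h_{\nu+1}$, so $\tau_{\nu+1}\approx h_{\nu+1}$. Moreover,
$$\beta^2h_{\nu+1}\lesssim G(\tau_{\nu+1})=G(s_\nu^+)\lesssim\beta h_\nu .$$
Together with (5.3), this gives $h_{\nu+1}\approx h_\nu/\beta$.

The function $F$ changes only on the intervals $[\tau_\nu,s_\nu^+]$, and on these $t\approx h_\nu$. Call $\nu$ *active* if $F$ does change there. In that case $M_r$ grows and is then constant on $[s_\nu^+,\tau_{\nu+1}]$. So there is a contact of rank $r$ in $[\tau_\nu,\tau_{\nu+1}]$. Using (5.3) we get
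$$h_{\nu-2}\le X(\tau_\nu)\le F(\tau_{\nu+1})=F(s_\nu^+)\lesssim\beta^2h_\nu .$$
Thus $F(s_\nu^+)\approx\beta^2h_\nu$.

There are infinitely many active indices, because $\underline F>0$. If $\nu<\nu'$ are consecutive active indices, then
$$\min_{[s_\nu^+,s_{\nu'}^+]}F(t)/t\approx\beta^2h_\nu/h_{\nu'}=\beta^Ne^{O(N\sqrt\beta)},\qquad N=\nu'-\nu+2.$$
These integers $N$ are bounded, again because $\underline F>0$. Taking the liminf gives (5.2).

For the converse, put $h_\nu=\beta^{-\nu}$ for $\nu\in\mathbb Z$. We keep a list of $n$ numbers, and let $P$ be its increasing rearrangement. Before move $\nu$, the list consists of $h_{\nu-2},h_{\nu-1},h_\nu$, together with $h_{\mu-2}$ for the $r$ largest multiples $\mu<\nu$ of $N-2$. Move $\nu$ raises one entry to $h_{\nu+1}$ at unit speed. This is the smallest entry if $N-2$ divides $\nu$, and the entry $h_{\nu-2}$ otherwise. By Observation 2.3 we obtain a proper template.

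During move $\nu$ we have $t\ge h_\nu$, $G\le(1+O(\beta))h_{\nu-1}$ and $F\le(1+O(\beta))h_{\nu-2}$. Until the moving entry reaches $h_{\nu-1}$, we have $G\ge h_{\nu-2}$ and $t\le(1+O(\beta))h_\nu$. Afterwards $G\ge h_{\nu-1}$ and $t\le(1+O(\beta))h_{\nu+1}$. So (5.1) holds.

Finally, $F$ grows only at times $t\approx h_\mu$ with $\mu$ divisible by $N-2$, and it then reaches a value $\approx h_{\mu-2}$. Hence $\underline F\approx\beta^N$. □

### 5.2. Two Limits

*Proof of Theorem 2.6.* Call $N$ an *index* of $x\in S(\beta)$ if (5.2) holds. Fix $y>1$ and let $\beta\to0$. An element of $S(y\beta)$ of index $N'$ has logarithm $N'(\log\beta+O_y(1))$. Suppose it lies within a bounded factor of an element of $S(\beta)$ of bounded index $N$. Then $N'=N$ for small $\beta$, and the ratio of the two elements tends to $y^N$.

We need a first-order way to keep the index bounded. Given $z>0$, a *partner* of $x\in S(\beta)$ is an element of $S(y\beta)\cap[x,2zx]$. Call $x$ *tame* if every $x_1\in S(\beta)$ with $x_1\ge x$ has a partner. Let $\Phi(y,z)$ be the following first-order statement:

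> $y>1$, $z>0$, and for every $\varepsilon>0$ there are $\beta\in(0,\varepsilon)$, a tame $x\in S(\beta)$, and $x'\in S(y\beta)$ with $|x'/x-z|<\varepsilon$.

We claim that for $y>1$, the statement $\Phi(y,z)$ holds exactly when $z=y^N$ for an integer $N\ge3$.

Choose $N_0\ge3$ with $y^{N_0}>2z$. For small $\beta$, elements of index $N_0$ exist and have no partner. Elements of larger index are smaller than these. So tame elements have index less than $N_0$, and $\Phi(y,z)$ implies $z=y^N$.

Conversely, let $z=y^N$ and let $x$ have index $N$. For small $\beta$, every $x_1\ge x$ in $S(\beta)$ has index at most $N$. An element of $S(y\beta)$ of the same index is then a partner of $x_1$. So $x$ is tame, and $\Phi(y,z)$ holds.

Now $(y^N-1)/(y-1)$ is at least $N$, and it tends to $N$ as $y\to1$. Therefore a real number $w$ is an integer $\ge3$ if and only if, for every $\varepsilon>0$, there are $y,z$ with
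$$\Phi(y,z),\qquad y<1+\varepsilon,\qquad\Big|\frac{z-1}{y-1}-w\Big|<\varepsilon .$$
This defines $\mathbb Z$. The remaining assertions follow from the Tarski–Seidenberg theorem and the undecidability of arithmetic. □

## 6. Templates That Compute — Proof of Theorem 2.7

### 6.1. Storing Data in a Template

Fix $D\ge1$ and put $n=2D+6$. Let $\mathcal A$ be the affine space of triples
$$\omega=(z^-,z,b)\in\mathbb R^D\times\mathbb R^D\times\mathbb R,\qquad \sum_i z_i^-=\sum_i z_i=1.$$
Let $\Omega\subset\mathcal A$ be the subset where $z\ge0$ and $0\le b\le1$. Define $V:\mathcal A\to\mathbb R^n$ by
$$V_1=4-3b,\qquad V_2=V_3=16,\qquad V_4=32+3b,$$
$$V_{2i+3}=8^{i+1}+z_i^-,\qquad V_{2i+4}=4(8^{i+1}+z_i)\qquad(1\le i\le D),$$
$$V_{n-1}=8^{D+2},\qquad V_n=4\cdot8^{D+2}.$$
This map is affine and injective, and the sum $\sigma$ of its coordinates is constant.

**Definition 6.1.** A *run* is a sequence $\omega_\nu=(z_\nu^-,z_\nu,b_\nu)\in\Omega$, $\nu\ge0$, such that for each $\nu$:

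1. $z_{\nu+1}^-=z_\nu$;
2. either $b_{\nu+1}=0$, or $(b_\nu,b_{\nu+1})=(0,1)$. ♡

**Lemma 6.2** (Runs give templates). *For every run with $z_0^-\ge0$ there is a proper template $P$ with the following properties.*

1. $\liminf\,(8^{D+2}P_2-P_n)/t=0$.
2. *For every linear form $\lambda$, and every $Q$ that is large enough in terms of $\lambda$ and $D$,*
$$\liminf_{t\to\infty}\frac{\lambda(P)+Q(P_3-P_2)}t=\liminf_{\nu\to\infty}\frac{\lambda(V(\omega_\nu))}\sigma .$$

*Proof.* Put $s_\nu=4^\nu\sigma$ and $P(s_\nu)=4^\nu V(\omega_\nu)$. Write $x=V(\omega_\nu)$ and $x'=V(\omega_{\nu+1})$. The definitions give $4x'_l\ge x_{l+1}$ for $2\le l<n$. In units of $4^\nu$, we move from $x$ to $4x'$ in four stages.

* For $l=3,\dots,n-1$ in turn, raise $P_l$ to $x_{l+1}$. Then raise $P_n$ to $4x_n'$.
* For $l=n-1,\dots,3$ in turn, raise $P_l$ to $4x'_l$.
* If $b_{\nu+1}=0$, raise $P_1$ to $16=P_2$. Otherwise $P_1$ already equals $4x'_1$.
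* Raise $P_2$ to $64=P_3$.

The rising index increases only across contacts, so $P$ is a template. It is proper because $b_\nu=0$ infinitely often. Along the path, $P_2\ge16$ and $P_n\le16\cdot8^{D+2}$, and both are equalities at the end of the first stage. This gives (1).

The gap $P_3-P_2$ opens at unit speed during the first rise and closes at unit speed during the last. In between it is at least $16\cdot4^\nu$. So $P_3(t)-P_2(t)\gg|t-s_\nu|$, where $s_\nu$ is the time of our sequence nearest to $t$. Since $P$ is Lipschitz,
$$\Big|\frac{\lambda(P(t))}t-\frac{\lambda(P(s_\nu))}{s_\nu}\Big|\ll_\lambda\frac{|t-s_\nu|}t .$$
For large $Q$, the quotient in (2) at time $t$ is therefore at least its value at $s_\nu$. This gives (2). □

A *limit template* is a locally uniform limit on $[1,\infty)$ of maps $t\mapsto P(t_\mu t)/t_\mu$, where $P$ is a template and $t_\mu\to\infty$. Every sequence $t_\mu\to\infty$ has a subsequence along which such a limit exists, because the maps are uniformly Lipschitz.

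A limit template has ordered nondecreasing coordinates with sum $t$. It also has turning times as in Observation 2.3. Indeed, on a compact interval without contacts of rank $l$, the approximating heights $M_l$ have the form $\max(c,t-c')$, and hence so does their limit.

**Lemma 6.3** (Templates give runs). *Let $P$ be a limit template with $P_n\le8^{D+2}P_2$. Suppose that $1$ is a contact of rank $2$, and that $\sigma P(s)/s\in V(\Omega)$ at every contact $s$ of rank $2$. Then these contacts are exactly the times $4^\nu$, $\nu\geq 0$, and the corresponding points of $\Omega$ form a run.*

*Proof.* At contacts of rank $2$, each of $P_2,P_{n-1},P_n$ is a fixed positive multiple of the time. In particular, $P_2$ and $P_3$ cannot both be constant on a nondegenerate interval that contains such a contact.

Let $s<s'$ be contacts of rank $2$, and let $3\le l<n$. Suppose that $(s,s')$ contains no contact of rank $l$. Since $P_n$ grows, the turning time $\tau$ exceeds $s$. Then $P_2$ and $P_3$ are constant on $[s,\tau]$, which is impossible. So there is a contact of rank $l$, and therefore
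$$P_l(s')\ge P_{l+1}(s)\qquad(3\le l<n). \tag{6.1}$$
Taking $l=n-1$ gives $s'\ge4s$.

Next, suppose that $(s,t)$ contains no contact of rank $2$. Evaluating $P_n\le8^{D+2}P_2$ at the turning time gives $P_n(t)\le8^{D+2}P_2(s)$. So there is a next contact $s'$ after $s$, and $s'\le4s$. Hence $s'=4s$.

Now (6.1) with $l=2i+3$ gives $z_{\nu+1}^-\ge z_\nu$ coordinatewise. Both vectors have sum $1$, so they are equal.

It remains to check the condition on $b$. If $P_1(s')=P_1(s)$, then $4(4-3b_{\nu+1})=4-3b_\nu$, which forces $(b_\nu,b_{\nu+1})=(0,1)$. If $P_1(s')>P_1(s)$, there is a contact of rank $1$ in $(s,s')$. Otherwise $P_2$ and $P_3$ would be constant on some $[\tau,s']$ with $\tau<s'$. Thus $P_1(s')\ge P_2(s)$, which forces $b_{\nu+1}=0$. □

### 6.2. A Machine Described by Linear Equations

Fix an effectively closed $W\subseteq[0,1]$. Consider the following algorithm, whose input is a binary expansion of $a\in[0,1]$. After reading $m$ digits, it halts if the corresponding closed dyadic interval lies in one of the first $m$ intervals that make up $\mathbb R\setminus W$. On any expansion of $a$, it runs forever exactly when $a\in W$.

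Implement this algorithm by a counter machine [Mi]. Each instruction increments a counter, tests and decrements a counter, reads a digit, or halts.

We turn the machine into a finite directed graph. Each edge carries a rational affine map from a rational polytope in $[0,1]^q$ into $[0,1]^q$. The $q$ *registers* hold the input $a$, its unread part $u$, a clock $\zeta$, and a number $\gamma=2^{-c}$ for each counter with value $c$. The vertices are the instructions together with a vertex *start*. The edges are as follows, and registers that are not mentioned stay unchanged.

* The edge from *start* to the first instruction sets $u=a$, $\zeta=1$, and every $\gamma=1$.
* An increment is an edge $\gamma\mapsto\gamma/2$.
* A test has two edges. One has domain $\gamma=1$. The other has domain $\gamma\le1/2$ and doubles $\gamma$.
* A read has two edges, namely $u\mapsto2u$ on $u\le1/2$ and $u\mapsto2u-1$ on $u\ge1/2$.
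* Every increment, test and read edge also halves $\zeta$.
* From every non-halting instruction there is a *restart* edge to *start*, with domain $\zeta=0$.

An exact computation from *start* never reaches $\zeta=0$ after the initialization, so it never restarts. Hence an infinite exact computation from *start* with input $a$ exists if and only if $a\in W$.

We next make every choice binary. If a vertex $v$ has outgoing edges $e_1,\dots,e_r$, add a chain $v\to v_1\to\dots\to v_r$ of identity edges, and let $e_j$ leave from $v_j$ instead of $v$. Give the identity edges the bit $0$ and the original edges the bit $1$. The new graph has the following properties:

* it has no loops;
* a vertex has at most one outgoing edge with each bit;
* two edges with bit $1$ are never consecutive;
* *start* has exactly one outgoing edge.

Let $1,\dots,D$ index the pairs consisting of an edge and a vertex of its domain. For such an index $i$, let $x_i\in[0,1]^q$ be that vertex of the domain and $y_i$ its image. Let $\operatorname{bit}(i)$, $\operatorname{src}(i)$ and $\operatorname{tar}(i)$ be the bit, source and target of the edge. Consider the following rational affine equations on $\mathcal A$:
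$$\sum_i z_i\operatorname{bit}(i)=b, \tag{6.2}$$
$$\sum_{\operatorname{src}(i)=v}z_i=\sum_{\operatorname{tar}(i)=v}z_i^-\quad\text{for every vertex }v, \tag{6.3}$$
$$\sum_i z_ix_i=\sum_i z_i^-y_i . \tag{6.4}$$
Let $\ell_{\rm in}$ be the input coordinate of $\sum z_ix_i$, and put $\ell_*=\sum_{\operatorname{src}(i)\ne\textit{start}}z_i$.

### 6.3. The Exponents

For each rational affine function $\ell$ on $\mathcal A$, choose a rational linear form $\lambda_\ell$ with $\lambda_\ell\circ V=\sigma\ell$. This is possible because $V$ is injective and its image lies in a hyperplane not containing $0$. Make a list of the following linear forms:

* first $\lambda_{\ell_{\rm in}}$ and $-\lambda_{\ell_{\rm in}}$;
* $\pm\lambda_\ell$ for each scalar equation $\ell=0$ in (6.2)–(6.4);
* $\lambda_\ell$ for $\ell=z_1,\dots,z_D,\ b,\ 1-b,\ \ell_*$;
* $\pm\lambda$, for $\lambda$ in a rational basis of the forms that vanish on $V(\mathcal A)$.

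Fix a positive integer $Q$ that is large enough for Lemma 6.2 to apply to all of them. The family $T$ consists of the forms $\lambda(P)+Q(P_3-P_2)$ for $\lambda$ in the list, followed by the two forms
$$T_*(P)=\lambda_{\ell_*}(P)+2Q(P_3-P_2)\qquad\text{and}\qquad 8^{D+2}P_2-P_n .$$

*Proof of Theorem 2.7.* Suppose that $a\in W$. For $m=1,2,\dots$ in turn, go from *start* through $m$ instructions of an infinite computation, replace $\zeta=2^{-m}$ by $0$, and restart. This gives an infinite path in the graph.

Let $b_\nu$ be the bit of its $\nu$-th edge. Let $z_\nu$ express the registers entering that edge as a convex combination of the vertices of its domain. Put $z^-_{\nu+1}=z_\nu$ and $z_0^-=z_0$. This is a run.

Along it $\ell_{\rm in}=a$. For $\nu\ge1$, equations (6.2) and (6.3) hold exactly, and the error in (6.4) tends to $0$. The functions $z_i$, $b$, $1-b$ and $\ell_*$ are nonnegative, and each vanishes infinitely often. For $z_i$ this is because consecutive edges are distinct. Lemma 6.2 and Theorem 2.2 now give $(a,-a,0,\dots,0)\in\operatorname{Spec}(T)$.

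Conversely, suppose that $\alpha=(a,-a,0,\dots,0)$ lies in $\operatorname{Spec}(T)$. Take a template with these exponents, and times $t_\mu\to\infty$ along which $T_*(P(t_\mu))/t_\mu\to0$. Passing to a limit template, still denoted by $P$, we have
$$T_j(P(t))\ge\alpha_jt\quad\text{for all $j$ and all $t\ge1$},\qquad T_*(P(1))=0.$$
Since $\lambda_{\ell_*}(P)+Q(P_3-P_2)\ge0$, it follows that $P_2(1)=P_3(1)$ and $\lambda_{\ell_*}(P(1))=0$.

At every contact $s$ of rank $2$, the term $Q(P_3-P_2)$ vanishes. The inequalities then say that $\sigma P(s)/s=V(\omega)$ for a point $\omega\in\Omega$ that satisfies (6.2)–(6.4) and $\ell_{\rm in}(\omega)=a$. In particular $a\in[0,1]$. By Lemma 6.3 these points form a run, and $\ell_*(\omega_0)=0$.

Thus $z_0$ is supported on the unique edge leaving *start*. Suppose that $z_\nu$ is supported on a single edge. By (6.3), $z_{\nu+1}$ is supported on edges leaving its target. Since $b_{\nu+1}\in\{0,1\}$, equation (6.2) selects exactly one of these edges. By induction the run follows a path in the graph.

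By (6.4), the registers $\sum_iz_{\nu,i}x_i$ evolve by the maps along this path. We have obtained an infinite exact computation from *start* with input $a$. Hence $a\in W$. □
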